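\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Bound states in the continuum in three-electron ions with a fixed nucleus}
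\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A doubly excited state of an atom is expected to autoionize unless a conservation law forbids it. We prove that this expectation fails for the Coulomb Hamiltonian of three electrons and an infinitely heavy nucleus, whose only parameter is the nuclear charge $Z$. For infinitely many real values of $Z$, this operator has an eigenvalue embedded in the continuous spectrum of the sector ${}^2S^e$, which is the symmetry sector of the ground state. These charges become dense at infinity: every large $Z$ lies within $O(Z^{-1/4})$ of one of them. The bound states are created by destructive interference between two Rydberg series. We reduce the three-electron problem exactly to a finite matrix problem, uniformly up to the series limit, and evaluate the two decay amplitudes explicitly.
\end{abstract}

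\noindent\textbf{Mathematics Subject Classification (MSC2020):} 81V45, 81Q10, 81U24, 35P25.

\smallskip
\noindent\textbf{Keywords:} bound state in the continuum, embedded eigenvalue, atomic Hamiltonian, autoionization, Rydberg series, Friedrich--Wintgen interference

\section{Introduction}

If the repulsion between the electrons of an atom is switched off, the Hamiltonian has many eigenvalues above its ionization threshold. With the repulsion restored, such a state can usually eject an electron, and the eigenvalue turns into a resonance. This process is known as \emph{autoionization}, and its mathematical theory goes back to Balslev and Combes \cite{BC} and Simon \cite{Simon}. Some states survive because the continuum at their energy has the wrong angular momentum, spin or parity; the state of unnatural parity in $\mathrm{H}^-$ is an example \cite{GP}. Such an eigenvalue is isolated once the Hamiltonian is restricted to its own symmetry sector.

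It is an old question whether an atom can have an eigenvalue that remains embedded after this restriction. Stillinger and Herrick \cite{SH} raised the question of such \emph{bound states in the continuum} in atoms and molecules, and constructed one for a model atom with a specially designed interaction. For the Coulomb interaction, it had been suggested that the two-electron ground state survives in the continuum at some non-integer nuclear charges \cite{Stillinger}, but high-order computations do not support this \cite{BFHM}. The general theorems point towards absence: there are no positive eigenvalues \cite{FH}, and embedded eigenvalues of $N$-body operators are removed by suitable small changes of the potentials \cite{AHS}. Neither result decides the question for the Coulomb potential at negative energies.

The states constructed here come from interference. Consider an ion with three electrons, two of which form a core. Just below the energy of the first excited core, the third electron can be ejected in a single way, leaving the core in its ground state. It can also be held in a Rydberg orbit around an excited core. Different excited cores give different Rydberg series, and these slide past one another as the nuclear charge varies. Where two levels nearly coincide, one can form a superposition whose two decay amplitudes cancel. For the right value of the charge, this superposition is an exact eigenfunction.

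This mechanism is due to Friedrich and Wintgen \cite{FW1,FW2}, who derived it for three coupled Coulomb channels within quantum defect theory \cite{Seaton} and proposed hydrogen in a magnetic field as a realization. It is now widely used in wave physics \cite{Hsu}, and has been reported in an ultracold gas \cite{Guthmann}. Bound states in the continuum have been computed in three-body models \cite{Happ}, and their existence has been proved for systems of coupled Schr\"odinger equations with adjustable parameters \cite{YL1,YL2}. For an atom, the existence of the channel model and the non-vanishing of its couplings both have to be derived from the Hamiltonian. We know of no earlier proof for an atom with a fixed nucleus.

In this work, we give such a proof for three electrons. We will first replace the eigenvalue problem by an equivalent system of five radial equations, taking full account of the Pauli principle (Proposition~\ref{prop:reduction}). A bound on the Coulomb Green's function that holds uniformly along a Rydberg series (Lemma~\ref{lem:closed}) then reduces this system to three scalar equations (Proposition~\ref{prop:matrix}). Next, we will compute the two decay amplitudes in the limit of large charge and show that neither vanishes (Proposition~\ref{prop:amplitudes}). This will give an embedded eigenvalue at a charge
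$$Z=\frac{64}{729}\,\frac{m^2n^2}{m^2-n^2}+O(1)$$
whenever $n$ is large, $m\ge2n$, and the crossing of the $m$th level of one series with the $n$th level of the other is not disturbed by a third series (Theorem~\ref{thm:bic}). Finally, we will show that these charges become dense at infinity (Theorem~\ref{thm:dense}). Throughout, $Z$ is a real parameter; we do not claim that any of the charges found is an integer.

\section{Three-electron ions}\label{sec:setup}

In atomic units, the Hamiltonian is
\begin{equation}\label{eq:H}
H(Z)=\sum_{i=1}^3\Big(-\frac12\Delta_i-\frac{Z}{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}.
\end{equation}
It acts on antisymmetric square-integrable functions of three positions $x_i\in\R^3$ and three spins, with the Sobolev space $H^2$ as its domain. We restrict it to the sector $\Hs$ of functions with total orbital angular momentum $0$, even parity, and total spin $S=S_z=\frac12$. This sector is denoted ${}^2S^e$. For large $Z$ it contains the ground state $1s^22s$.

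We set $q=1/(Z-2)$ and assume that $q>0$ is small. After a dilation, $H(Z)$ becomes $q^{-2}H_q$, where
$$H_q=h_1+h_2+h_3+q\Big(\sum_{i<j}\frac1{|x_i-x_j|}-\sum_{i}\frac2{|x_i|}\Big),\qquad h=-\frac12\Delta-\frac1{|x|}.$$
With this scaling, a distant electron sees the charge $1$ for every $q$. Indeed, $H_q=H_q^c+h_3+qI$, where
$$H_q^c=h_1+h_2+q\Big(\frac1{|x_1-x_2|}-\frac2{|x_1|}-\frac2{|x_2|}\Big),\qquad I=\frac1{|x_1-x_3|}+\frac1{|x_2-x_3|}-\frac2{|x_3|}.$$
The eigenvalues of $h$ are $e_n=-1/(2n^2)$, and we denote its radial parts by
$$h_\ell=-\frac12\frac{\mathrm d^2}{\mathrm dr^2}+\frac{\ell(\ell+1)}{2r^2}-\frac1r\qquad\text{on }L^2(0,\infty).$$
We write $\jb{x}=(1+|x|^2)^{1/2}$. Constants $C$ are independent of $q$, of the energy, and of the integers $m,n$.

\subsection{Thresholds and channels}

The two lowest eigenvalues of $H_0^c$ are $-1$ and $-\frac58$. Their eigenspaces consist of five terms, which we number as follows:
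$$
\begin{array}{c|ccccc}
j&0&1&2&3&4\\ \hline
\text{core}&1s^2\;{}^1S&1s2s\;{}^3S&1s2p\;{}^3P&1s2s\;{}^1S&1s2p\;{}^1P\\
\ell_j&0&0&1&0&1
\end{array}
$$
Within each eigenspace, no symmetry type is repeated. Analytic perturbation theory \cite{Kato} therefore gives real-analytic eigenvalues $\tau_j(q)$ of $H_q^c$, called \emph{thresholds}, and real normalized eigenfunctions $\Phi(q)$. By the Combes--Thomas argument \cite{CT}, there is an $a>0$ such that
\begin{equation}\label{eq:decay}
q\mapsto e^{a(\jb{x_1}+\jb{x_2})}\Phi(q)\quad\text{is analytic near $q=0$, with values in }H^2.
\end{equation}
The direct and exchange Coulomb integrals are $\frac{17}{81}$ and $\frac{16}{729}$ for $1s2s$, and $\frac{59}{243}$ and $\frac{112}{6561}$ for $1s2p$ (see \cite{BS,CS}). The one-body part of the perturbation shifts the four excited terms equally at first order. Hence
\begin{equation}\label{eq:split}
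\sigma_j(q):=\tau_j(q)-\tau_1(q)=s_jq+O(q^2),\qquad (s_2,s_3,s_4)=\frac{(248,\,288,\,472)}{6561}.
\end{equation}

To obtain a state in $\Hs$ from the $j$th core, the third electron must have angular momentum $\ell_j$. There is then exactly one way to couple the angular momenta and spins. Let $\Theta_j(q)$ be the resulting real normalized function of $x_1$, $x_2$, $x_3/|x_3|$ and the three spins. For radial functions $f=(f_0,\dots,f_4)$, we define
$$T_qf=\sum_{j=0}^4\Theta_j(q)\frac{f_j(|x_3|)}{|x_3|},\qquad \J_qf=\sqrt3\,\A T_qf,\qquad \B_qf=\sqrt3\,\A IT_qf,$$
where $\A$ is the orthogonal projection onto antisymmetric functions. We refer to $f_j$ as the component in the $j$th \emph{channel}.

For an energy $E$, we put $\epsilon_j=E-\tau_j(q)$ and abbreviate $((h_{\ell_j}-\epsilon_j)f_j)_j$ to $(h-\epsilon)f$. Since $\A$ commutes with $H_q$,
\begin{equation}\label{eq:intertwine}
(H_q-E)\J_qf=\J_q(h-\epsilon)f+q\B_qf.
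\end{equation}
Applying this to wave packets in channel $0$ that move to infinity shows that the essential spectrum of $H_q$ on $\Hs$ contains $[\tau_0(q),\infty)$. We will work at energies $E$ slightly below $\tau_1(q)$. There $\epsilon_0$ is close to $\frac38$, so channel $0$ is open and $E$ lies in the interior of the continuous spectrum. The other four channels are closed.

\section{Green's functions and channel formulation}

\subsection{Reduction to five radial equations}

Let $\F_j$ be the orthogonal complement in $L^2(0,\infty)$ of the eigenfunctions of $h_{\ell_j}$ with $n\le2$, and let $\F=\bigoplus_j\F_j$. We write $\F_+$ and $\F_-$ for the spaces of functions that satisfy the same orthogonality conditions and have finite norms
$$\|f\|_+=\|\jb{r}f\|,\qquad \|f\|_-=\|f/r\|,$$
respectively. Note that $|\langle f,g\rangle|\le\|f\|_-\|g\|_+$. By Hardy's inequality, $\F\cap D(h)\subset\F_-$. Finally, $\Hs_+$ and $\Hs_+^2$ are the spaces of $\Psi\in\Hs$ for which $\jb{x}\Psi$ belongs to $L^2$ and to $H^2$, where $x=(x_1,x_2,x_3)$.

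For $f\in\F$, the outer electron in $T_0f$ is orthogonal to all the core orbitals. Thus $\J_0:\F\to\Hs$ is an isometry. Let $p_i$ and $p_i'$ project the $i$th electron onto the orbitals with $n\le2$ and with $n=2$. The projection onto the range of $\J_0$ is
\begin{equation}\label{eq:P}
\Pi=\J_0\J_0^*=\sum_{k=1}^3(1-p_k)(p_ip_j-p_i'p_j'),\qquad\{i,j,k\}=\{1,2,3\}.
\end{equation}
It commutes with $H_0$. We put $Q=1-\Pi$.

\begin{lemma}\label{lem:Q}
For $|E+\frac58|\le\frac1{200}$, the operator $(H_0-E)^{-1}Q$ is uniformly bounded from $\Hs$ to $H^2$ and from $\Hs_+$ to $\Hs_+^2$.
\end{lemma}

\begin{proof}
We sort the states in the range of $Q$ by the number of electrons with $n\le2$. If there are three, the energy is $-\frac98$, $-\frac34$ or $-\frac38$. If there are two, both have $n=2$, and the energy is at least $-\frac14-\frac1{18}$. If there is at most one, the energy is at least $-\frac12-\frac19=-\frac58+\frac1{72}$. This proves the first bound.

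On the range of $\Pi$ we have $H_0\ge-1-\frac1{18}$. Hence $R=(H_0+\Pi-E)^{-1}$ is uniformly bounded from $\Hs$ to $H^2$, and $(H_0-E)^{-1}Q=RQ$. Let $w=\jb{x}/(1+\kappa\jb{x})$ with $0<\kappa\le1$. Its first and second derivatives are bounded uniformly in $\kappa$. The kernels of $p_i$ and $p_i'$ decay exponentially, so $[\Pi,w]$ is uniformly bounded by \eqref{eq:P}. Also, $[H_0,w]$ is uniformly bounded from $H^1$ to $L^2$. The second bound follows from the identity $wR=Rw+R[H_0+\Pi,w]R$ on letting $\kappa\to0$.
\end{proof}

\begin{lemma}\label{lem:B}
The operator $\B_q:\F_-\to\Hs_+$ is bounded and depends analytically on $q$ near $0$. The same holds for $\J_q$ as an operator from $\F$ to $\Hs$, from $\F_+$ to $\Hs_+$, and from $\F\cap D(h)$ to $H^2$.
\end{lemma}

\begin{proof}
The statements about $\J_q$ follow from \eqref{eq:decay}. For $\B_q$, it is enough to show that
$$\iint\jb{x}^2|I|^2|\Phi(x_1,x_2)|^2\de x_1\de x_2\le\frac C{|x_3|^2}\big\|e^{a(\jb{x_1}+\jb{x_2})}\Phi\big\|_{H^1}^2.$$
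For $|x_3|\le1$, this follows from Hardy's inequality in $x_1$ and $x_2$. Let $|x_3|\ge1$. In the region $|x_1|,|x_2|\le|x_3|/2$, we have $|I|\le C(|x_1|+|x_2|)|x_3|^{-2}$, which gives the bound. By Hardy's inequality again, the remaining region contributes an amount that is exponentially small in $|x_3|$.
\end{proof}

We now eliminate the range of $Q$ by a variant of Feshbach's method \cite{Feshbach}. Consider
$$\M_q(g,w)=\J_qg+(H_q-E)w,$$
both as a map $\F\oplus(Q\Hs\cap H^2)\to\Hs$ and as a map $\F_+\oplus(Q\Hs\cap\Hs_+^2)\to\Hs_+$. By Lemma~\ref{lem:Q}, it is invertible in both settings when $q=0$, with
$$\M_0^{-1}\Psi=\big(\J_0^*\Psi,\ (H_0-E)^{-1}Q\Psi\big).$$
By Lemma~\ref{lem:B} and Hardy's inequality, $\M_q-\M_0=O(q)$ in both operator norms. So $\M_q$ is invertible for small $q$, and we may define
$$(\W f,\Y f)=\M_q^{-1}\B_qf,\qquad f\in\F_-.$$
The operator $\W:\F_-\to\F_+$ is real and norm-continuous in $(q,E)$. Uniformly in $E$, it satisfies
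\begin{equation}\label{eq:W}
\W=\J_0^*\B_0+O(q).
\end{equation}
We will not need $\W$ to be symmetric.

\begin{prop}\label{prop:reduction}
Assume that $q$ is small and $|E+\frac58|\le\frac1{200}$. The map $f\mapsto\J_qf-q\Y f$ is a linear bijection from the solutions $f\in\F\cap D(h)$ of
\begin{equation}\label{eq:channel}
(h-\epsilon)f+q\W f=0
\end{equation}
onto the kernel of $H_q-E$ in $\Hs$.
\end{prop}

\begin{proof}
The map $(f,w)\mapsto\J_qf+w$ is an isomorphism from $(\F\cap D(h))\oplus(Q\Hs\cap H^2)$ onto $\Hs\cap H^2$. This is clear for $q=0$, and follows for small $q$ from Lemma~\ref{lem:B}. By \eqref{eq:intertwine},
$$(H_q-E)(\J_qf+w)=\M_q\big((h-\epsilon)f,\,w\big)+q\B_qf.$$
The right-hand side vanishes precisely when $(h-\epsilon)f=-q\W f$ and $w=-q\Y f$.
\end{proof}

\subsection{Coulomb Green's functions}

We recall some facts about $h_\ell$ for $\ell\in\{0,1\}$; see \cite{BS,LL}. Let $\varphi_{e_n}$ be $n^{3/2}$ times the normalized eigenfunction with eigenvalue $e_n$. For $t>0$, let $\varphi_t$ be the energy-normalized regular solution of $h_\ell\varphi=t\varphi$, and let $\varphi_0(r)=\sqrt{2r}\,J_{2\ell+1}(\sqrt{8r})$. We take all these functions positive near $r=0$. Then, for real $\epsilon$ outside the spectrum,
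\begin{equation}\label{eq:spectral}
(h_\ell-\epsilon)^{-1}=\sum_{k>\ell}\frac{\varphi_{e_k}\langle\varphi_{e_k},\cdot\rangle}{k^3(e_k-\epsilon)}+\int_0^\infty\frac{\varphi_t\langle\varphi_t,\cdot\rangle}{t-\epsilon}\de t.
\end{equation}
For $t\in\{e_n\}\cup[0,1]$, we have $\varphi_t(r)\sim N(t)r^{\ell+1}$ as $r\to0$, where $N(t)=N(0)+O(|t|)$. Moreover,
\begin{equation}\label{eq:norm}
\|\varphi_{e_n}\|_-^2=\|\varphi_0\|_-^2=\frac1{\ell+1/2}.
\end{equation}

\begin{lemma}\label{lem:holder}
For $t\in\{e_n\}\cup[0,1]$, we have $\|\varphi_t-\varphi_0\|_-\le C|t|^{1/12}$.
\end{lemma}

\begin{proof}
Let $t\in[0,1]$ and $p(r)=2t+2/r-\ell(\ell+1)/r^2$. For $r\ge4$, we have $p\ge1/r$ and $p^{-1/4}|(p^{-1/4})''|\le Cr^{-3/2}$. The Liouville--Green bound \cite[Chapter~6]{Olver} therefore gives $|\varphi_t(r)|\le Cr^{1/4}$ for $r\ge1$, uniformly in $t$. Together with \eqref{eq:norm}, this proves the claim when $|t|$ is bounded away from $0$.

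Let $|t|$ be small and put $\rho=|t|^{-1/3}$. All zero-energy solutions are $O(r^{1/4})$ at infinity, and $|t|\rho^{3/2}$ is small. Variation of constants thus gives $|\varphi_t-\varphi_0|\le C|t|r$ for $r\le1$, and $|\varphi_t-\varphi_0|\le C|t|r^{7/4}$ for $1\le r\le\rho$. Consequently,
$$\|1_{r<\rho}(\varphi_t-\varphi_0)\|_-\le C|t|^{7/12}.$$
For $t\ge0$, we have $\|1_{r>\rho}\varphi_t\|_-^2\le C\rho^{-1/2}=C|t|^{1/6}$. For $t=e_n$, the equality of norms in \eqref{eq:norm} gives
$$\|1_{r>\rho}\varphi_t\|_-^2=\|1_{r>\rho}\varphi_0\|_-^2+O(|t|^{7/12})\le C|t|^{1/6}.$$
These bounds prove the claim.
\end{proof}

The next lemma shows that a whole Rydberg series acts as a bounded operator once its nearest level is removed.

\begin{lemma}\label{lem:closed}
Let $\epsilon=-1/(2\nu^2)$, where $|\nu-n|\le\frac12$ for an integer $n\ge4$. Let $G^\perp$ be the operator \eqref{eq:spectral} with the terms $k\le2$ and $k=n$ removed. Then $\|G^\perp F\|_-\le C\|F\|_+$, with $C$ independent of $n$ and $\nu$.
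\end{lemma}

\begin{proof}
The integral over $t\ge1$ is uniformly bounded from $L^2$ to $D(h_\ell)$, which is sufficient by Hardy's inequality. For the other terms, we note that
\begin{equation}\label{eq:fraction}
\frac1{k^3(e_k-\epsilon)}=\frac{2\nu^2}{k(k^2-\nu^2)}=\frac1{k-\nu}+\frac1{k+\nu}-\frac2k.
\end{equation}
By Lemma~\ref{lem:holder}, replacing each $\varphi_{e_k}$ and $\varphi_t$ by $\varphi_0$ causes an error of norm at most
$$C\sum_{k\ne n}\frac{\nu^2\,k^{-1/6}}{k\,|k^2-\nu^2|}+C\int_0^1\frac{t^{1/12}}{t-\epsilon}\de t\le C\big(1+\nu^{-1/6}\log\nu\big).$$
What remains is $\varphi_0\langle\varphi_0,\cdot\rangle$ multiplied by
$$\sum_{k\ge3,\ k\ne n}\Big(\frac1{k-\nu}+\frac1{k+\nu}-\frac2k\Big)+\log(1+2\nu^2).$$
The sum equals $-2\log\nu+O(1)$, so this factor is bounded.
\end{proof}

We conclude this section with the open channel, for which $\ell=0$.

\begin{lemma}\label{lem:open}
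For $\epsilon\in[\frac14,\frac12]$, there is a real operator $G_0$, norm-continuous in $\epsilon$, from channel $0$ of $\F_+$ to channel $0$ of $\F_-$, with the following property. The equation $(h_0-\epsilon)f=F$ has a solution $f\in D(h_0)$ if and only if $\langle\varphi_\epsilon,F\rangle=0$, and the solution is then $f=G_0F$.
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_\epsilon$. Choose a second real solution $\chi$, depending continuously on $\epsilon$, with $\varphi'\chi-\varphi\chi'=2$. Both solutions are uniformly bounded, and so are their derivatives for $r\ge1$. Set
$$G_0F(r)=\chi(r)\int_0^r\varphi F+\varphi(r)\int_r^\infty\chi F,$$
so that $(h_0-\epsilon)G_0F=F$. The kernel is $O(\min(r,r',1))$. Hence $r^{-1}G_0\jb{r}^{-1}$ is a Hilbert--Schmidt operator, and it is continuous in $\epsilon$ by dominated convergence. Integration by parts shows that $G_0F$ inherits from $F$ its orthogonality to the $1s$ and $2s$ eigenfunctions.

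If $\langle\varphi,F\rangle=0$, then $|G_0F(r)|\le C\int_r^\infty|F|$. The right-hand side has $L^2$ norm at most $C\|rF\|$ by Hardy's inequality. Since also $G_0F/r\in L^2$, the equation shows that $G_0F\in D(h_0)$. Conversely, if $f\in D(h_0)$ is a solution, integration by parts gives $\langle\varphi,F\rangle=0$. Then $f-G_0F$ is a square-integrable multiple of $\varphi$, so it vanishes.
\end{proof}

\section{Characterization of embedded eigenvalues}

For $E<\tau_1(q)$, we define the \emph{effective quantum numbers}
$$\nu_j=(-2\epsilon_j)^{-1/2},\qquad j=1,\dots,4.$$
They satisfy $\nu_j^{-2}=\nu_1^{-2}+2\sigma_j(q)$. By \eqref{eq:split}, $\sigma_3$ has an analytic inverse near $0$, so we may use $(\nu_1,\nu_3)$ as coordinates in place of $(q,E)$. In these coordinates,
\begin{equation}\label{eq:nu}
\nu_j^{-2}=\nu_1^{-2}+\vartheta_j(\nu_3^{-2}-\nu_1^{-2}),\qquad j=2,4,
\end{equation}
where $\vartheta_j$ is analytic near $0$, with $\vartheta_j(0)=0$, $\vartheta_2'(0)=\frac{31}{36}$ and $\vartheta_4'(0)=\frac{59}{36}$.

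Let $n$ be a large integer and let $m\ge2n$. For a fixed $\delta\in(0,\frac14]$, we define the square
$$U_{m,n}=\{|\nu_1-m|\le\delta,\ |\nu_3-n|\le\delta\}.$$
Within distance $1$ of its centre, $q$ is comparable to $n^{-2}$, $E=-\frac58+O(n^{-2})$, and $\nu_2,\nu_4$ are comparable to $n$. Differentiating \eqref{eq:nu} gives
\begin{equation}\label{eq:dnu}
\frac{\partial\nu_j}{\partial\nu_3}=O(1),\qquad\frac{\partial\nu_j}{\partial\nu_1}=O\big((n/m)^3\big),\qquad j=2,4.
\end{equation}
We call the pair $(m,n)$ \emph{admissible} if, at the centre of $U_{m,n}$,
$$\dist(\nu_2,\Z)\ge\tfrac1{10}\qquad\text{and}\qquad\dist(\nu_4,\Z)\ge\tfrac1{10}.$$
Using \eqref{eq:dnu}, we fix $\delta$, independently of $m$ and $n$, so that both distances are at least $\frac1{20}$ throughout every admissible square.

On an admissible square, let $G:\F_+\to\F_-$ be the following diagonal operator. In channel $0$ it is $G_0$. In channels $1$ and $3$ it is $G^\perp$, with the levels $m$ and $n$ removed, respectively. In channels $2$ and $4$ it is the full resolvent. By Lemmas~\ref{lem:closed} and~\ref{lem:open}, together with \eqref{eq:norm} and \eqref{eq:fraction}, the norm of $G$ is bounded independently of $m$ and $n$. It is also norm-continuous on each square.

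Let $\psi_0$, $\psi_1$ and $\psi_3$ be the functions $\varphi_{\epsilon_0}$, $\varphi_{e_m}$ and $\varphi_{e_n}$, placed in channels $0$, $1$ and $3$. For large $n$, the operator $1+qG\W$ is invertible on $\F_-$, and we define
\begin{equation}\label{eq:K}
K_{ij}=\big\langle\psi_i,\W(1+qG\W)^{-1}\psi_j\big\rangle,\qquad i\in\{0,1,3\},\quad j\in\{1,3\}.
\end{equation}
These are real continuous functions on $U_{m,n}$, bounded independently of $m$ and $n$. We also introduce the \emph{detunings}
\begin{equation}\label{eq:eta}
\eta_1=m^3(\epsilon_1-e_m)=\frac{m(m+\nu_1)}{2\nu_1^2}(\nu_1-m),\qquad\eta_3=n^3(\epsilon_3-e_n)=\frac{n(n+\nu_3)}{2\nu_3^2}(\nu_3-n).
\end{equation}
Both fractions lie between $\frac12$ and $2$.

\begin{prop}\label{prop:matrix}
Assume that $(m,n)$ is admissible, that $n$ is large, and that $(q,E)\in U_{m,n}$. The kernel of $H_q-E$ in $\Hs$ is isomorphic to the space of solutions $(\alpha_1,\alpha_3)$ of
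\begin{align}
K_{01}\alpha_1+K_{03}\alpha_3&=0,\label{eq:dark}\\
\eta_i\alpha_i&=q\,(K_{i1}\alpha_1+K_{i3}\alpha_3),\qquad i=1,3.\label{eq:level}
\end{align}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:reduction}, we may study \eqref{eq:channel}. Write $f=\alpha_1\psi_1+\alpha_3\psi_3+f'$, with $f'$ orthogonal to $\psi_1$ and $\psi_3$. Since $\|\psi_1\|^2=m^3$ and $\|\psi_3\|^2=n^3$, the components of \eqref{eq:channel} along these two vectors read $\eta_i\alpha_i=q\langle\psi_i,\W f\rangle$. By Lemma~\ref{lem:open}, the remaining components are equivalent to
$$f'=-qG\W f,\qquad\langle\psi_0,\W f\rangle=0.$$
The first of these equations says that
\begin{equation}\label{eq:f}
f=(1+qG\W)^{-1}(\alpha_1\psi_1+\alpha_3\psi_3).
\end{equation}
Substituting this into the other equations gives \eqref{eq:dark} and \eqref{eq:level}.

Conversely, suppose that \eqref{eq:dark} and \eqref{eq:level} hold, and define $f\in\F_-$ by \eqref{eq:f}. Its closed components belong to $D(h)$, because $G$ maps $L^2$ into $D(h)$ in those channels. Its open component belongs to $D(h)$ by \eqref{eq:dark} and Lemma~\ref{lem:open}. Thus $f$ solves \eqref{eq:channel}, and its coefficients along $\psi_1$ and $\psi_3$ are $\alpha_1$ and $\alpha_3$.
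\end{proof}

\begin{remark}
The coefficients $K_{01}$ and $K_{03}$ are the amplitudes with which the two Rydberg levels decay into the open channel, and \eqref{eq:dark} says that these decays cancel. Equations \eqref{eq:dark} and \eqref{eq:level} are an exact counterpart of the three-channel model of \cite{FW1}.
\end{remark}

\section{Decay amplitudes}

We now compute the limits of $K_{01}$ and $K_{03}$. Up to positive factors, the radial functions of the $1s$ and $2s$ orbitals are
$$u_1=re^{-r},\qquad u_2=r\big(1-\tfrac r2\big)e^{-r/2}.$$
Likewise, for $\ell=0$, the functions $\varphi_0$ and $\varphi_{3/8}$ are positive multiples of $rR_0$ and $rR$, where
\begin{equation}\label{eq:R}
R_0''=-\frac2rR_0'-\frac2rR_0,\qquad R''=-\frac2rR'-\Big(\frac2r+\frac34\Big)R,\qquad R_0(0)=R(0)=1.
\end{equation}
We define the direct and exchange integrals
\begin{align*}
D&=\int_0^\infty\Big(\int_0^\infty\frac{u_1(r)u_2(r)}{\max(r,s)}\de r\Big)s^2R_0(s)R(s)\de s,\\
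X&=\int_0^\infty\!\!\int_0^\infty\frac{u_1(r)\,rR_0(r)\;u_2(s)\,sR(s)}{\max(r,s)}\de r\de s.
\end{align*}

\begin{lemma}\label{lem:limit}
There is a constant $N_*>0$ such that, for a suitable choice of the signs of the $\Theta_j$,
$$K_{01}\to-N_*\sqrt{\tfrac32}\,X,\qquad K_{03}\to\frac{N_*}{\sqrt2}\,(2D-X)\qquad\text{as }n\to\infty,$$
uniformly over all admissible squares $U_{m,n}$.
\end{lemma}

\begin{proof}
By \eqref{eq:W} and \eqref{eq:K}, $K_{0j}=\langle\J_0\psi_0,\B_0\psi_j\rangle+O(q)$. In the norm $\|\cdot\|_-$, the radial function of $\psi_0$ tends to $\varphi:=\varphi_{3/8}$. Those of $\psi_1$ and $\psi_3$ tend to $\varphi_0$, by Lemma~\ref{lem:holder}. It remains to compute the matrix element for these limits.

In terms of Slater determinants, the open channel is $|1s\up\,1s\dn\,\varphi\up|$. With
$$\Psi_a=|1s\up\,2s\dn\,\varphi_0\up|,\qquad\Psi_b=|1s\dn\,2s\up\,\varphi_0\up|,\qquad\Psi_c=|1s\up\,2s\up\,\varphi_0\dn|,$$
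channel $3$ is $(\Psi_a-\Psi_b)/\sqrt2$ and channel $1$ is $(2\Psi_c-\Psi_a-\Psi_b)/\sqrt6$. The operator $\B_0$ inserts the factor $I$ before antisymmetrization, when the third electron occupies $\varphi_0$.

The open channel contains no $2s$ orbital, so the term $-2/|x_3|$ in $I$ contributes nothing. For the same reason, in each two-body term of $I$ the spectator must be the $1s$ electron. The two terms contribute equally and give the usual Slater--Condon rule \cite{CS}. The contributions of $\Psi_a$, $\Psi_b$ and $\Psi_c$ are therefore
$$N_*D,\qquad-N_*(D-X),\qquad-N_*X,$$
where $N_*$ is the product of the four radial normalization factors. Taking the two linear combinations proves the claim.
\end{proof}

Both integrals can be expressed through the function
$$\Lambda(\lambda)=\int_0^\infty re^{-\lambda r}R_0(r)R(r)\de r.$$

\begin{lemma}\label{lem:moments}
Let $a_1=\Lambda(\frac32)$ and $a_2=-\Lambda'(\frac32)$. Then $D=\frac4{27}a_1$ and $X=\frac{20}3a_2-3a_1$.
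\end{lemma}

\begin{proof}
Let $a_p$, $b_p$, $c_p$ and $d_p$ be the integrals of $R_0R$, $R_0'R$, $R_0R'$ and $R_0'R'$ against $r^pe^{-3r/2}$. This agrees with the definition of $a_1$ and $a_2$. Integrating by parts and using \eqref{eq:R}, we find for $p\ge1$ that
\begin{align*}
\tfrac32a_p-p\,a_{p-1}&=b_p+c_p,\\
\tfrac32b_p-(p-2)b_{p-1}&=d_p-2a_{p-1},\\
\tfrac32c_p-(p-2)c_{p-1}&=d_p-2a_{p-1}-\tfrac34a_p,\\
\tfrac32d_p-(p-4)d_{p-1}&=-2b_{p-1}-2c_{p-1}-\tfrac34b_p.
\end{align*}
The first three relations, for $p=2$ and $p=3$, give
\begin{align*}
b_2&=a_2-a_1,&c_2&=\tfrac12a_2-a_1,&d_2&=\tfrac32a_2+\tfrac12a_1,\\
b_3&=a_3-\tfrac43a_2,&c_3&=\tfrac12a_3-\tfrac53a_2,&d_3&=\tfrac32a_3-a_2+a_1.
\end{align*}
The fourth relation, for $p=3$, then gives $a_3=\frac23(a_1-a_2)$.

The inner integral in $D$ equals $\frac2{27}(2+3s)e^{-3s/2}$. Hence $D=\frac2{27}(2a_2+3a_3)=\frac4{27}a_1$.

For $X$, we write $1/\max(r,s)=\int_{\max(r,s)}^\infty t^{-2}\de t$. The radial equations yield the Wronskian identities
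\begin{align*}
\int_0^tu_1\,rR_0\de r&=-t^2e^{-t}(R_0+R_0'),\\
\int_0^tu_2\,rR\de r&=-t^2e^{-t/2}\Big(\big(1-\tfrac t4\big)R+\big(1-\tfrac t2\big)R'\Big),
\end{align*}
with the right-hand sides evaluated at $t$. Multiplying these and integrating against $t^{-2}$, we obtain
$$X=a_2+b_2+c_2+d_2-\tfrac14(a_3+b_3)-\tfrac12(c_3+d_3)=\tfrac{20}3a_2-3a_1.\qquad\qedhere$$
\end{proof}

The next formula is a limiting case of the classical integrals of products of Coulomb functions (see the appendix of \cite{LL}). We include a short proof.

\begin{lemma}\label{lem:laplace}
Let $k^2=\frac34$ and $w(p)=\exp\big(-\frac2k\arctan\frac kp\big)$. For $\lambda>0$,
$$\Lambda(\lambda)=\frac{w(\lambda)\,e^{\lambda\xi}}{\lambda^2+k^2}\,R(\xi),\qquad\text{where}\quad\xi=-\frac2{\lambda^2+k^2}.$$
\end{lemma}

\begin{proof}
The function $w(p)=\big(\frac{p+\iu k}{p-\iu k}\big)^{\iu/k}$ is holomorphic off a cut joining $\pm\iu k$. It satisfies $(p^2+k^2)w'=2w$, and $w=1-2/p+O(p^{-2})$ at infinity. Comparing with \eqref{eq:R}, we see that
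$$R(r)=-\frac1{4\pi\iu}\oint e^{pr}w(p)\de p,$$
where the contour encircles the cut. We take it close to the segment $[-\iu k,\iu k]$. The power series of $R_0$ gives $\int_0^\infty re^{-sr}R_0\de r=s^{-2}e^{-2/s}$, so
$$\Lambda(\lambda)=-\frac1{4\pi\iu}\oint\frac{e^{-2/(\lambda-p)}}{(\lambda-p)^2}\,w(p)\de p.$$
We substitute $\tilde p=(\lambda^2+k^2)/(\lambda-p)-\lambda$. This M\"obius map fixes $\pm\iu k$ and sends $\lambda$ to infinity, so $w(p)=w(\lambda)w(\tilde p)$, with the cut moved accordingly. Since $-2/(\lambda-p)=\xi(\tilde p+\lambda)$ and $\de\tilde p=(\lambda^2+k^2)(\lambda-p)^{-2}\de p$, the formula follows.
\end{proof}

\begin{prop}\label{prop:amplitudes}
It holds that $0<X<2D$. Consequently, for large $n$, both $|K_{01}|$ and $|K_{03}|$ are bounded below on every admissible square by a positive constant independent of $m$ and $n$.
\end{prop}

\begin{proof}
At $\lambda=\frac32$, we have $\lambda^2+k^2=3$, $\xi=-\frac23$ and $\xi'=\frac23$. Let $P>0$ be the factor multiplying $R(\xi)$ in Lemma~\ref{lem:laplace}. Its logarithmic derivative at this point is
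$$\frac23+\xi+\lambda\xi'-\frac{2\lambda}3=0.$$
Hence $a_1=PR(\xi)$ and $a_2=P\xi R'(\xi)$. If $t_j$ denotes the $j$th term of the Taylor series of $R$ about $0$, evaluated at $-\frac23$, then
$$a_1=P\sum_{j\ge0}t_j,\qquad a_2=P\sum_{j\ge0}jt_j.$$
By \eqref{eq:R}, $j(j+1)t_j=\frac43t_{j-1}-\frac13t_{j-2}$, with $t_{-1}=0$. Thus
$$t_0=1,\qquad t_1=\tfrac23,\qquad t_2=\tfrac5{54},\qquad t_3=-\tfrac2{243},\qquad t_4=-\tfrac{61}{29160},\qquad t_5=-\tfrac1{656100},$$
and $|t_6|<2\cdot10^{-5}$. For $j\ge7$, the recurrence gives $|t_j|\le\frac1{30}\max(|t_{j-1}|,|t_{j-2}|)$. It follows that $\sum_{j\ge5}j|t_j|<3\cdot10^{-4}$, and so
$$1.748<a_1/P<1.750,\qquad0.818<a_2/P<0.820.$$
Lemma~\ref{lem:moments} now gives $0.20<X/P<0.23$ and $0.51<2D/P<0.52$. The last assertion follows from Lemma~\ref{lem:limit}.
\end{proof}

\section{Existence of bound states in the continuum}

We can now prove the main result. Let $\Sigma(Z)=q^{-2}\tau_0(q)$ be the ionization threshold of $H(Z)$, that is, the ground state energy of the two-electron ion.

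\begin{thm}\label{thm:bic}
There are constants $n_0$ and $C$ such that the following holds for every admissible pair $(m,n)$ with $n\ge n_0$ and $m\ge2n$.
\begin{itemize}
\item[(i)] There is a point $(q,E)\in U_{m,n}$ such that $E$ is a simple eigenvalue of $H_q$ on $\Hs$. Consequently, for the charge $Z=2+1/q$, the operator $H(Z)$ has an eigenvalue $\mathcal E=q^{-2}E$ in the sector ${}^2S^e$, lying in the interior of the continuous spectrum of that sector. Moreover,
$$\Big|Z-\frac{64}{729}\,\frac{m^2n^2}{m^2-n^2}\Big|\le C,\qquad\Big|\mathcal E-\Sigma(Z)-\frac38Z^2\Big|\le CZ.$$
\item[(ii)] Every point of $U_{m,n}$ at which $E$ is an eigenvalue of $H_q$ on $\Hs$ satisfies
$$|\nu_1-m|+|\nu_3-n|\le Cn^{-2}.$$
\end{itemize}
\end{thm}

\begin{proof}
By Proposition~\ref{prop:amplitudes}, the solutions of \eqref{eq:dark} are the multiples of $(K_{03},-K_{01})$, and both entries are nonzero. Proposition~\ref{prop:matrix} therefore shows that $E$ is an eigenvalue, necessarily simple, if and only if the two functions
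$$\Gamma_1=\eta_1-q\Big(K_{11}-\frac{K_{13}K_{01}}{K_{03}}\Big),\qquad\Gamma_3=\eta_3-q\Big(K_{33}-\frac{K_{31}K_{03}}{K_{01}}\Big)$$
vanish. These functions are real and continuous on $U_{m,n}$, and $\Gamma_i=\eta_i+O(n^{-2})$. Together with \eqref{eq:eta}, this proves (ii).

On the sides $\nu_1=m\pm\delta$ we have $\pm\eta_1\ge\delta/2$, so $\pm\Gamma_1>0$ for large $n$. Similarly, $\pm\Gamma_3>0$ on the sides $\nu_3=n\pm\delta$. By the Poincar\'e--Miranda theorem, $\Gamma_1$ and $\Gamma_3$ have a common zero in $U_{m,n}$.

At this point, (ii) and \eqref{eq:split} give
$$2s_3q+O(q^2)=\nu_3^{-2}-\nu_1^{-2}=n^{-2}-m^{-2}+O(n^{-5}).$$
Since $2s_3=\frac{64}{729}$ and $q$ is comparable to $n^{-2}$, the formula for $Z$ follows. Finally, $E-\tau_0(q)=\frac38+O(q)$. This gives the formula for $\mathcal E$, and places it in the interior of the continuous spectrum, as noted in Section~\ref{sec:setup}.
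\end{proof}

\begin{remark}
Part (ii) shows that these eigenvalues are not protected by a hidden symmetry. If the electron repulsion is kept in the core but the coupling $\W$ is dropped, there are embedded eigenvalues along the whole of the lines $\nu_1=m$ and $\nu_3=n$. For the true Hamiltonian, they disappear everywhere in the square except very close to the crossing.
\end{remark}

It remains to show that admissible pairs are plentiful. Let $\mathcal Z$ be the set of charges $Z>2$ for which $H(Z)$ has an eigenvalue above $\Sigma(Z)$ in the sector ${}^2S^e$.

\begin{thm}\label{thm:dense}
The set $\mathcal Z$ is unbounded. More precisely, there is a constant $C$ with the following properties.
\begin{itemize}
\item[(i)] For every sufficiently large real number $Z_*$, we have $\dist(Z_*,\mathcal Z)\le CZ_*^{-1/4}$.
\item[(ii)] For all $n$ in a set of integers of lower density greater than $\frac12$, there are infinitely many pairs $(Z,\mathcal E)$ such that $|Z-\frac{64}{729}n^2|\le C$ and $\mathcal E>\Sigma(Z)$ is an eigenvalue of $H(Z)$ in the sector ${}^2S^e$.
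\end{itemize}
\end{thm}

\begin{proof}[Proof of (i)]
Fix $q_*=1/(Z_*-2)$ and put $n_*=(2\sigma_3(q_*))^{-1/2}$, which is comparable to $Z_*^{1/2}$. We vary the energy, using $\nu_3\in[n_*-5,n_*-1]$ as the parameter. Then $\nu_1^{-2}=\nu_3^{-2}-n_*^{-2}$, so $\nu_1$ is comparable to $n_*^{3/2}$. Since $q$ is fixed, $\nu_j^{-2}-\nu_3^{-2}$ is constant, and $\mathrm d\nu_j/\mathrm d\nu_3=(\nu_j/\nu_3)^3$. By \eqref{eq:nu}, as $Z_*\to\infty$,
$$\frac{\mathrm d\nu_2}{\mathrm d\nu_3}\to\Big(\frac{36}{31}\Big)^{3/2}=1.251\ldots,\qquad\frac{\mathrm d\nu_4}{\mathrm d\nu_3}\to\Big(\frac{36}{59}\Big)^{3/2}=0.476\ldots.$$

Consider four consecutive integer values of $\nu_3$ in this interval. The first three multiples of $1.251\ldots$ are at distance more than $0.24$ from $\Z$. So $\dist(\nu_2,\Z)<0.11$ for at most one of the four values. Similarly, $\dist(\nu_4,\Z)<0.11$ cannot hold for two consecutive values, so it holds for at most two. Hence there is an integer value $\nu_3=n$ at which both distances are at least $0.11$.

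Let $m$ be an integer nearest to the corresponding value of $\nu_1$. By \eqref{eq:dnu}, changing $\nu_1$ to $m$ with $\nu_3$ fixed changes $\nu_2$ and $\nu_4$ by $O(n^{-3/2})$. Thus $(m,n)$ is admissible. At the point $(q,E)$ given by Theorem~\ref{thm:bic}, we have
$$2\sigma_3(q)-2\sigma_3(q_*)=O(m^{-3}+n^{-5})=O(n^{-9/2}).$$
Therefore $|q-q_*|\le Cn^{-9/2}$, and $|Z-Z_*|\le Cn^4|q-q_*|\le CZ_*^{-1/4}$.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $m\ge n^2$. At the centre of $U_{m,n}$, equation \eqref{eq:nu} gives
$$\nu_2=\frac{6n}{\sqrt{31}}+O(n^{-1}),\qquad\nu_4=\frac{6n}{\sqrt{59}}+O(n^{-1}),$$
uniformly in $m$. Both slopes are irrational. By Weyl's equidistribution theorem, the integers $n$ for which both leading terms are at distance at least $0.11$ from $\Z$ have lower density at least $1-2\cdot0.22=0.56$. For every large $n$ of this kind, all the pairs $(m,n)$ with $m\ge n^2$ are admissible. Their squares are disjoint, so Theorem~\ref{thm:bic} gives infinitely many distinct pairs $(Z,\mathcal E)$. Each satisfies $Z=\frac{64}{729}n^2+O(1)$.
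\end{proof}

\section{Concluding remarks}

We have shown that the Coulomb Hamiltonian of three electrons and a fixed nucleus can have eigenvalues inside the continuum of their own symmetry sector. No external field, nuclear motion or modified interaction is involved. It follows that no theorem can exclude such eigenvalues for all nuclear charges, or even for all sufficiently large ones. By Theorem~\ref{thm:dense}, an exclusion theorem for large integer charges would have to distinguish each of them from real charges only $O(Z^{-1/4})$ away.

The third electron is used in an essential way. The repulsion within a two-electron core splits its first excited level, and this splitting is what moves one Rydberg series past another as $Z$ varies. We have not computed the constant $n_0$, so the results give no information about any particular small charge. Whether $\mathcal Z$ contains an integer remains open.

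\begin{thebibliography}{99}\small

\bibitem{AHS} S.~Agmon, I.~Herbst and E.~Skibsted. Perturbation of embedded eigenvalues in the generalized $N$-body problem. \emph{Comm. Math. Phys.}, 122:411--438, 1989.

\bibitem{BFHM} J.~D. Baker, D.~E. Freund, R.~N. Hill and J.~D. Morgan~III. Radius of convergence and analytic behavior of the $1/Z$ expansion. \emph{Phys. Rev. A}, 41:1247, 1990.

\bibitem{BC} E.~Balslev and J.-M. Combes. Spectral properties of many-body Schr\"odinger operators with dilatation-analytic interactions. \emph{Comm. Math. Phys.}, 22:280--294, 1971.

\bibitem{BS} H.~A. Bethe and E.~E. Salpeter. \emph{Quantum Mechanics of One- and Two-Electron Atoms}. Springer, 1957.

\bibitem{CT} J.-M. Combes and L.~Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.}, 34:251--270, 1973.

\bibitem{CS} E.~U. Condon and G.~H. Shortley. \emph{The Theory of Atomic Spectra}. Cambridge University Press, 1935.

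\bibitem{Feshbach} H.~Feshbach. A unified theory of nuclear reactions. II. \emph{Ann. Phys.}, 19:287--313, 1962.

\bibitem{FW1} H.~Friedrich and D.~Wintgen. Physical realization of bound states in the continuum. \emph{Phys. Rev. A}, 31:3964--3966, 1985.

\bibitem{FW2} H.~Friedrich and D.~Wintgen. Interfering resonances and bound states in the continuum. \emph{Phys. Rev. A}, 32:3231--3242, 1985.

\bibitem{FH} R.~Froese and I.~Herbst. Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators. \emph{Comm. Math. Phys.}, 87:429--447, 1982.

\bibitem{GP} H.~Grosse and L.~Pittner. On the number of unnatural parity bound states of the $\mathrm H^-$ ion. \emph{J. Math. Phys.}, 24:1142, 1983.

\bibitem{Guthmann} A.~Guthmann, L.~M. Kienesberger, F.~Lang, E.~Lippi and A.~Widera. Engineering a bound state in the continuum via quantum interference. arXiv:2602.07809, 2026.

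\bibitem{Happ} L.~Happ. From three-body resonances to bound states in a continuum: pole trajectories. arXiv:2601.11188, 2026.

\bibitem{Hsu} C.~W. Hsu, B.~Zhen, A.~D. Stone, J.~D. Joannopoulos and M.~Solja\v{c}i\'c. Bound states in the continuum. \emph{Nat. Rev. Mater.}, 1:16048, 2016.

\bibitem{Kato} T.~Kato. \emph{Perturbation Theory for Linear Operators}. Springer, 2nd edition, 1976.

\bibitem{LL} L.~D. Landau and E.~M. Lifshitz. \emph{Quantum Mechanics: Non-Relativistic Theory}. Pergamon, 3rd edition, 1977.

\bibitem{Olver} F.~W.~J. Olver. \emph{Asymptotics and Special Functions}. Academic Press, 1974.

\bibitem{Seaton} M.~J. Seaton. Quantum defect theory. \emph{Rep. Prog. Phys.}, 46:167--257, 1983.

\bibitem{Simon} B.~Simon. Resonances in $n$-body quantum systems with dilatation analytic potentials and the foundations of time-dependent perturbation theory. \emph{Ann. of Math.}, 97:247--274, 1973.

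\bibitem{Stillinger} F.~H. Stillinger. Ground-state energy of two-electron atoms. \emph{J. Chem. Phys.}, 45:3623, 1966.

\bibitem{SH} F.~H. Stillinger and D.~R. Herrick. Bound states in the continuum. \emph{Phys. Rev. A}, 11:446--454, 1975.

\bibitem{YL1} X.~Yu and Y.~Y. Lu. Existence of Friedrich--Wintgen bound states in the continuum: system of Schr\"odinger equations. \emph{SIAM J. Appl. Math.}

\bibitem{YL2} X.~Yu and Y.~Y. Lu. Existence of single-resonance parametric bound states in the continuum: system of Schr\"odinger equations. arXiv:2611.33784, 2026.

\end{thebibliography}

\end{document}
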